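\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mass concentration at the blowup time]{Mass concentration at the blowup time for mass-critical Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mass quantization conjecture of Merle and Rapha\"el for the focusing mass-critical NLS, in every dimension and for all $H^1$ data. At a finite blowup time $T$, the density $|u(t)|^2$ converges to finitely many point masses, each at least as heavy as the ground state, plus the density of an $L^2$ function to which the solution converges strongly elsewhere. The convergence has the rate $\sqrt{T-t}$ in the Wasserstein distance. For data of finite variance the result also holds with time-dependent potentials of quadratic growth, such as anisotropic harmonic traps.

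The proof rests on an a priori bound, depending only on the mass, for the kinetic energy outside a bounded number of parabolic balls. Without potential, this bound also shows that every $H^1$ solution of negative energy blows up in finite time, and that every global solution of finite variance splits into a free wave and finitely many clusters moving at constant velocities.
\end{abstract}

\maketitle

\section{Introduction}

This article determines where the mass goes when a large solution of the focusing mass-critical equation
\begin{equation}\label{e:nls}
 i\partial_t u=\Bigl(-\frac12\Delta+V(t,x)\Bigr)u-|u|^{\frac4d}u,\qquad x\in\R^d,\quad d\ge1,
\end{equation}
breaks down. Put $p=2+\frac4d$. The mass $\|u(t)\|_{L^2}^2$ is conserved, and when $V=0$ so is the energy
\[
 E(u)=\int\frac12|\nabla u|^2-\frac{d}{d+2}|u|^p\,dx .
\]
The symbol $E$ keeps this meaning when $V\ne0$. Let $Q$ be the positive radial decaying solution of $\frac12\Delta Q+Q^{1+4/d}=Q$. For $V=0$, solutions with mass below $\|Q\|_{L^2}^2$ are global and scatter, by Dodson's theorem~\cite{Dodson}. At and above this mass they may blow up.

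The general theory of blowup is built on concentration. Refined Strichartz estimates, developed by Bourgain, Merle--Vega and B\'egout--Vargas~\cite{Bourgain,MV,BV}, show that a wave with nontrivial spacetime norm concentrates at some time, position and scale. Jao--Killip--Visan~\cite{JKV} and Jao~\cite{Jao} extended them to potentials of quadratic growth. When $V=0$, they imply that a solution blowing up at time $T$ places a definite amount of mass in balls of radius $\sqrt{T-t}$ along a sequence of times. For $H^1$ solutions, at least $\|Q\|_{L^2}^2$ concentrates in shrinking balls~\cite{MT,HK}. Without symmetry, these arguments do not tell us whether the balls settle down, nor what happens to the remaining mass. Merle and Rapha\"el formulated the expected answer.

\begin{conjecture}[Merle--Rapha\"el~\cite{MR}]
Let $V=0$, and let $u$ be an $H^1$ solution which blows up at time $T<\infty$. Then there are points $x_1,\dots,x_k$, numbers $m_j\ge\|Q\|_{L^2}^2$, and $u^*\in L^2$ such that, as $t\to T$,
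\[
 |u(t)|^2\rightharpoonup\sum_{j=1}^km_j\delta_{x_j}+|u^*|^2,
 \qquad
 u(t)\to u^*\ \text{ in }L^2\Bigl(\R^d\setminus\bigcup_jB(x_j,R)\Bigr)\text{ for all }R>0 .
\]
\end{conjecture}

They proved it for masses slightly above $\|Q\|_{L^2}^2$, in the dimensions where a certain spectral property is available, through a detailed analysis of the flow near $Q$. For large data of finite variance, Nawa~\cite{Nawa} obtained, along a sequence of times, finitely many point masses plus a residual measure. The conjecture has to accommodate quite different behaviors, including blowup at several points~\cite{Merle}, blowup at the pseudoconformal rate with nonzero $u^*$~\cite{BW}, and collisions of several bubbles~\cite{MaR}. To our knowledge it has remained open for general data. We prove it in a quantitative form.

\subsection{The setup}

Write $\Sigma=\{f\in H^1:xf\in L^2\}$. A \emph{solution} on an interval $I$ means a solution of~\eqref{e:nls} in one of the following two settings.
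\begin{itemize}
\item[(A)] $V=0$ and $u\in C(I;H^1)$.
\item[(B)] $V$ is smooth and real, $\partial_x^\alpha V\in L^\infty$ for $|\alpha|\ge2$, and $|V|+|\partial_tV|\lesssim\langle x\rangle^2$. The solution belongs to $C(I;\Sigma)$.
\end{itemize}
The potentials in (B) are of the type studied in~\cite{Jao}, with some added regularity in time. They include all harmonic oscillators $\sum_j\omega_j^2x_j^2$. For the local theory see~\cite{Cazenave,Carles}.

\begin{theorem}\label{t:main}
Let $u$ be a solution of mass $M$ on $[0,T)$, where $T<\infty$. There exist $u^*\in L^2$, a finite set $S=\{x_1,\dots,x_k\}$, and numbers $m_j\ge\|Q\|_{L^2}^2$ with $M=\|u^*\|_{L^2}^2+\sum_jm_j$, such that the following hold with $C=C(d,M)$.
\begin{enumerate}
\item[(i)] For all $t$ close enough to $T$ and all bounded Lipschitz functions $\phi$,
\[
 \Bigl|\int\phi|u(t)|^2\,dx-\int\phi|u^*|^2\,dx-\sum_jm_j\phi(x_j)\Bigr|\le C\sqrt{T-t}\,\|\nabla\phi\|_{L^\infty}.
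\]
\item[(ii)] If $R(t)\to0$ and $R(t)/\sqrt{T-t}\to\infty$ as $t\to T$, then
\[
 \int_{|x-x_j|\le R(t)}|u(t)|^2\,dx\to m_j,\qquad
 \int_{\dist(x,S)>R(t)}|u(t)-u^*|^2\,dx\to0 .
\]
\item[(iii)] For all small enough $\tau>0$,
\[
 \int_{T-2\tau}^{T-\tau}\int_{\dist(x,S)>C\sqrt\tau}|\nabla u|^2\,dx\,dt\le C .
\]
\end{enumerate}
The set $S$ is nonempty if and only if $\|\nabla u(t)\|_{L^2}$ is unbounded on $[0,T)$.
\end{theorem}

In particular the conjecture is true. The exponent $\frac12$ in (i) and (ii) cannot be increased, since the log-log solutions concentrate at the scale $\sqrt{(T-t)/\log|\log(T-t)|}$; see~\cite{MR} and the references there.

Theorem~\ref{t:main} comes from an estimate which makes no reference to blowup. Call a solution \emph{normalized} on $I$ if for all $t\in I$
\begin{equation}\label{e:normal}
 E(u(t))\le1,\qquad \|u(t)\nabla V(t)\|_{L^2}\le1,\qquad\|\nabla^2V(t)\|_{L^\infty}\le1 .
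\end{equation}
Any solution on a bounded interval $[0,T)$ becomes normalized after a rescaling (Lemma~\ref{l:normal}). Note that~\eqref{e:normal} puts no restriction on $\|\nabla u\|_{L^2}$.

\begin{theorem}\label{t:apriori}
There are constants $\varepsilon=\varepsilon(d)>0$ and $C=C(d,M)$ with the following property. If $u$ is a normalized solution on $[-2,2]$ with mass at most $M$, then there is a set $X\subset\R^d$ of at most $C$ points such that
\begin{equation}\label{e:apriori}
 \int_{-1}^1\Bigl(|E(u(t))|+\int_{\dist(x,X)>2}|\nabla u|^2\,dx\Bigr)dt\le C .
\end{equation}
Moreover, each $y\in X$ satisfies $\|u(t)\|_{L^2(B(y,2))}>\varepsilon$ for some $t\in[-2,2]$.
\end{theorem}

\subsection{The main ideas}

Our model is von Zeipel's theorem in celestial mechanics: if the moment of inertia stays bounded up to a singularity of the $N$-body problem, then the positions of the bodies converge (see~\cite{McGehee}). Its proof selects a maximally clustered configuration and uses convexity of the moment of inertia of the cluster centers. Related convex weights appear in Graf's work on quantum $N$-body scattering~\cite{Graf}.

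We test the mass against a sum of bumps, each of which is an inverted parabola near its center. The virial identity is exact for quadratic weights, so the very large kinetic and potential energies near the centers enter only through the total energy. The weighted mass is then almost convex in time, as long as no concentration occurs away from the centers. By pigeonholing, we choose centers which capture nearly as much mass as is possible at any nearby time. A convex function which is nearly maximal at an interior point is nearly constant. Hence these centers keep their mass, and maximality forbids concentration anywhere else.

The obstacle to this plan is the familiar one for truncated virial identities. Where a bump stops being quadratic, the identity controls tangential derivatives only with a degenerate weight. For $d\ge2$ this is too weak to absorb the potential energy at a fixed time, even if the local mass is small. Ogawa and Tsutsumi~\cite{OT} avoid the problem by assuming radial symmetry. We instead integrate in time and use dispersion. In a region of small mass, $\iint|u|^p$ is bounded by the \emph{square root} of the kinetic energy in a slightly larger region. This sublinear dependence lets us close the estimate by iterating over nested regions, as is customary in elliptic regularity theory~\cite{GG}.

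\subsection{Applications to long time behavior}

Glassey's virial argument~\cite{Glassey} shows that solutions with negative energy and finite variance blow up in finite time. The variance assumption was removed for radial data and in one dimension by Ogawa and Tsutsumi~\cite{OT,OT1}, and near the ground state mass by Merle and Rapha\"el~\cite{MRannals}. For general $H^1$ data, the results we are aware of leave open the possibility of a global solution with unbounded gradient~\cite{Nawa,DWZ}. Theorem~\ref{t:apriori} excludes it.

\begin{theorem}\label{t:negative}
Let $V=0$. An $H^1$ solution with mass $M$ and energy $E<0$ blows up in finite time in both time directions. Its maximal interval of existence has length at most $C(d,M)/|E|$.
\end{theorem}

The pseudoconformal symmetry converts Theorem~\ref{t:main} into a statement about global solutions.

\begin{corollary}\label{c:global}
Let $V=0$, and let $u\in C([0,\infty);\Sigma)$ be a solution of mass $M$. There exist $u_+\in L^2$, distinct velocities $v_1,\dots,v_k$ with $k\ge0$, and numbers $m_j\ge\|Q\|_{L^2}^2$ with $M=\|u_+\|_{L^2}^2+\sum_jm_j$, such that
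\[
 \int_{|x-v_jt|\le R(t)}|u(t)|^2\,dx\to m_j,\qquad
 \int_{\min_j|x-v_jt|>R(t)}|u(t)-e^{\frac{it\Delta}2}u_+|^2\,dx\to0
\]
as $t\to\infty$, whenever $R(t)/t\to0$ and $R(t)/\sqrt t\to\infty$.
\end{corollary}

Decompositions into a free wave and a weakly localized part were obtained for other nonlinearities by Tao~\cite{Tao} and Liu--Soffer~\cite{LS}, assuming a uniform $H^1$ bound together with high dimension or radial symmetry. Corollary~\ref{c:global} needs none of these assumptions.

\begin{remark}
Our results stop short of soliton resolution. They do not describe the solution inside the concentration balls, nor which values $m_j\ge\|Q\|_{L^2}^2$ occur. The proofs use the energy and do not apply to data which are merely in $L^2$.
\end{remark}

\section{Preliminaries}

\subsection{Notation}

Balls $B(x,r)$ are closed. For a finite set $X$ we write $B(X,r)=\bigcup_{y\in X}B(y,r)$, and $\dist(x,\emptyset)=\infty$. A set is \emph{$r$-separated} if distinct points of it are at distance at least $r$. We denote the mass distribution by
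\[
 d\mu_t=|u(t,x)|^2\,dx .
\]

\subsection{The virial identity and scaling}

We use the standard identities
\begin{align}
 \frac{d}{dt}\int b\,d\mu_t&=\int\nabla b\cdot\operatorname{Im}(\bar u\nabla u)\,dx,\label{e:flux}\\
 \frac{d^2}{dt^2}\int b\,d\mu_t&=\int\nabla^2b(\nabla u,\nabla\bar u)-\frac2{d+2}\Delta b\,|u|^p-\Bigl(\frac14\Delta^2b+\nabla b\cdot\nabla V\Bigr)|u|^2\,dx .\label{e:virial}
\end{align}
The first holds for bounded Lipschitz $b$. The second holds for $b\in C^4_c$, and in setting (B) also for $b=|x|^2/2$; see~\cite{Cazenave,Carles}.

For $\tau>0$ and $t_0\in\R$, the function
\begin{equation}\label{e:scaling}
 u_\tau(t,x)=\tau^{d/4}u(t_0+\tau t,\sqrt\tau x)
\end{equation}
solves~\eqref{e:nls} with the potential $\tau V(t_0+\tau t,\sqrt\tau x)$. This rescaling preserves the mass and $\iint|\nabla u|^2\,dx\,dt$. It multiplies the three quantities in~\eqref{e:normal} by $\tau$, $\tau^{3/2}$ and $\tau^2$, respectively.

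\begin{lemma}\label{l:normal}
If $u$ is a solution on $[0,T)$ with $T<\infty$, then $u_\tau$ is normalized for all small enough $\tau$.
\end{lemma}

\begin{proof}
In setting (A) this follows from energy conservation. In setting (B), we have $|\nabla V|\lesssim\langle x\rangle$ by Taylor's formula. Let $Y(t)=1+\sup_{s\le t}\int|x|^2\,d\mu_s$. The identity
\[
 \frac d{dt}\Bigl(E(u)+\int V\,d\mu_t\Bigr)=\int\partial_tV\,d\mu_t
\]
gives $|E(u(t))|\lesssim Y(t)$ on $[0,T)$. By~\eqref{e:virial},
\[
 \frac{d^2}{dt^2}\int\frac{|x|^2}2\,d\mu_t=2E(u)-\int x\cdot\nabla V\,d\mu_t\lesssim Y(t).
\]
Gronwall's inequality shows that $Y$ is bounded. Hence the quantities in~\eqref{e:normal} are bounded on $[0,T)$.
\end{proof}

\subsection{Standard estimates}

If $(i\partial_t+\frac12\Delta)v=f+g$ on an interval $J$ containing $t_0$, the Strichartz inequality states that
\begin{equation}\label{e:str}
 \|v\|_{L^\infty_tL^2_x}+\|v\|_{L^p_{t,x}}\le C_0\bigl(\|v(t_0)\|_{L^2}+\|f\|_{L^{p'}_{t,x}}+\|g\|_{L^1_tL^2_x}\bigr),\qquad C_0=C_0(d).
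\end{equation}
If $J=[t_0,T)$ is bounded and the right side is finite, then $v(t)$ converges in $L^2$ as $t\to T$. This follows by applying~\eqref{e:str} to the Duhamel integral over intervals close to $T$.

On a cube $q$ of diameter $h$, the Gagliardo--Nirenberg inequality reads
\begin{equation}\label{e:gn}
 \int_q|f|^p\le C_1\|f\|_{L^2(q)}^{4/d}\int_q\bigl(|\nabla f|^2+h^{-2}|f|^2\bigr),\qquad C_1=C_1(d).
\end{equation}
We now fix $\delta>0$ and $0<\varepsilon\le1$, depending only on $d$, so that
\begin{equation}\label{e:constants}
 C_0\delta^{\frac4{dp}}=\frac12,\qquad(4C_0\varepsilon)^p\le\frac\delta8,\qquad C_1\varepsilon^{4/d}\le\frac14 .
\end{equation}

The next result is used only to prove that $m_j\ge\|Q\|_{L^2}^2$.

\begin{theorem}[Dodson~\cite{Dodson}]\label{t:dodson}
Let $V=0$ and $M_1<\|Q\|_{L^2}^2$. Every $L^2$ initial datum of mass at most $M_1$ generates a global solution $U$ of~\eqref{e:nls}, and $\|U\|_{L^p(\R\times\R^d)}\le C(d,M_1)$.
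\end{theorem}

That the bound depends only on the mass is a consequence of the minimal blowup solution theorem of~\cite{TVZ}.

\section{A local Strichartz estimate}

In this section we bound the spacetime norm in a region of small mass. No assumption is made on the solution outside that region.

\begin{lemma}\label{l:local}
Let $u$ be normalized on a compact interval $J$, and let $0<h\le\frac12$. Suppose $\mu_t(B(x_0,2h))\le\varepsilon^2$ for all $t\in J$. Then
\[
 \int_J\int_{B(x_0,h)}|u|^p\,dx\,dt\lesssim_d1+h^{-2}F,\qquad F:=\int_J\bigl(1+\|\nabla u(t)\|_{L^2(B(x_0,2h))}\bigr)\,dt .
\]
\end{lemma}

\begin{proof}
For $h\le a\le2h$, let $\Pi(a)=\int_J\int_{B(x_0,a)}|u|^p$. This is finite because $H^1\subset L^p$. Given $h\le a<a'\le2h$, choose a smooth cutoff $0\le\chi\le1$ which equals $1$ on $B(x_0,a)$, is supported in $B(x_0,a')$, and satisfies $|\nabla\chi|+|\Delta\chi|\lesssim(a'-a)^{-2}$. Let $\gamma'(t)=V(t,x_0)$. Then $v=e^{i\gamma}\chi u$ solves
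\[
 \Bigl(i\partial_t+\frac12\Delta\Bigr)v=-|u|^{\frac4d}v+g,\qquad
 g=e^{i\gamma}\Bigl(\nabla\chi\cdot\nabla u+\frac12u\Delta\chi+(V-V(t,x_0))\chi u\Bigr).
\]
On the support of $\chi$ we have $|V-V(t,x_0)|\le|\nabla V|+1$. Therefore~\eqref{e:normal} gives
\[
 \|g\|_{L^1_tL^2_x(J\times\R^d)}\lesssim(a'-a)^{-2}F .
\]

Partition $J$ into at most $1+\delta^{-1}\Pi(a')+\varepsilon^{-1}\|g\|_{L^1_tL^2_x}$ intervals $J'$, on each of which
\[
 \int_{J'}\int_{B(x_0,a')}|u|^p\le\delta,\qquad\|g\|_{L^1_tL^2_x(J'\times\R^d)}\le\varepsilon .
\]
We have $\|v(t)\|_{L^2}\le\varepsilon$ at all times. So on each $J'$, the estimate~\eqref{e:str}, H\"older's inequality and~\eqref{e:constants} give
\[
 \|v\|_{L^p_{t,x}}\le2C_0\varepsilon+\tfrac12\|v\|_{L^p_{t,x}},\qquad\text{hence}\qquad\|v\|_{L^p_{t,x}}^p\le\delta/8 .
\]
Summing over $J'$, we obtain
\[
 \Pi(a)\le\tfrac18\Pi(a')+C\bigl(1+(a'-a)^{-2}F\bigr).
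\]
The factor $\frac18$ does not depend on $a'-a$. Iterating along the radii $2h-2^{-n}h$ yields
\[
 \Pi(h)\le8^{-n}\Pi(2h)+C\sum_{j<n}8^{-j}\bigl(1+4^{j+1}h^{-2}F\bigr).
\]
Let $n\to\infty$.
\end{proof}

\section{A localized virial estimate}

Let $\zeta\in C^3(\R)$ be the function with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$, and $\zeta'(s)=140s^3(1-s)^3$ on $[0,1]$. It is nondecreasing, $\zeta(s)\gtrsim s^4$ on $[0,1]$, and $\int_0^1\zeta=\frac12$.

Fix $0<r\le1$ and a finite $4r$-separated set $X$, possibly empty. For $1\le\rho\le2$ define
\[
 D(x)=r^{-2}\dist(x,X)^2,\qquad b_\rho(x)=\frac{r^2}2\int_{D(x)}^\infty\bigl(1-\zeta(s-\rho)\bigr)\,ds .
\]
Then $b_\rho$ is a sum of disjointly supported $C^4$ bumps, and it vanishes where $D\ge3$. If $y\in X$ and $|x-y|<2r$, then $\nabla b_\rho=-(1-\zeta(D-\rho))(x-y)$, so
\[
 A_\rho:=I+\nabla^2b_\rho=\zeta(D-\rho)I+2r^{-2}\zeta'(D-\rho)\,(x-y)\otimes(x-y).
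\]
Thus $A_\rho$ is bounded uniformly in $\rho$, and
\begin{equation}\label{e:A}
 A_\rho\ge\zeta(D-\rho)I\ \text{ on }\R^d,\qquad A_\rho=0\ \text{ on }\{D\le\rho\},\qquad A_\rho=I\ \text{ on }\{D\ge3\}.
\end{equation}

We measure the mass captured by $X$ with the weight $w=\frac4{5r^2}b_2$, setting
\[
 N(t)=\int w\,d\mu_t .
\]
The weight $w$ is a nonincreasing function of $D$, equal to $1-\frac25D$ where $D\le2$. In particular,
\begin{equation}\label{e:w}
 0\le w\le1,\qquad\operatorname{supp}w\subset B(X,2r),\qquad1-w(x)\ge\tfrac15\ \text{ if }\dist(x,X)\ge\tfrac34r .
\end{equation}

Say that $X$ is \emph{admissible} on a time interval $I$, at scale $r$, if
\begin{equation}\label{e:admissible}
 \mu_t(B(x,r/4))\le\varepsilon^2\qquad\text{whenever }t\in I\text{ and }\dist(x,X)\ge r .
\end{equation}

\begin{proposition}\label{p:virial}
Let $u$ be normalized on $I=[t_1,t_2]$, where $|I|\le1$, with mass at most $M$. Suppose $X$ is admissible on $I$ and has at most $L$ points. Put $G(t)=\min(t-t_1,t_2-t)$. Then
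\begin{equation}\label{e:kinetic}
 \int_IG(t)\Bigl(|E(u(t))|+\int_{\dist(x,X)\ge2r}|\nabla u|^2\,dx\Bigr)dt\le C,
\end{equation}
and for $0\le\theta\le1$,
\begin{equation}\label{e:convex}
 N(\theta t_1+(1-\theta)t_2)\le\theta N(t_1)+(1-\theta)N(t_2)+C|I| .
\end{equation}
The constant $C$ depends only on $d$, $M$, $L$ and $r$.
\end{proposition}

\begin{proof}
All constants in this proof may depend on $d,M,L,r$. Let $Z_\rho(t)=\int b_\rho\,d\mu_t$. Substituting $\nabla^2b_\rho=A_\rho-I$ in~\eqref{e:virial} and using~\eqref{e:normal}, we get
\[
 Z_\rho''=-2E(u)+\int A_\rho(\nabla u,\nabla\bar u)\,dx-\frac2{d+2}\int\operatorname{tr}A_\rho\,|u|^p\,dx+O(1).
\]

Tile $\R^d$ by cubes of diameter $r/4$. A cube which meets $\{D\ge4\}$ lies in $\{D\ge3\}$, since $(7/4)^2>3$. It carries mass at most $\varepsilon^2$ by~\eqref{e:admissible}. Summing~\eqref{e:gn} over these cubes gives
\[
 \frac{2d}{d+2}\int_{D\ge4}|u|^p\le\frac12\int_{D\ge3}|\nabla u|^2+C .
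\]
In view of~\eqref{e:A}, it follows that
\begin{equation}\label{e:Z}
 Z_\rho''\ge-2E(u)+\frac12\int\zeta(D-\rho)|\nabla u|^2\,dx-C\int_{\rho\le D\le4}|u|^p\,dx-C .
\end{equation}

It remains to control the integral over the annuli $\{\rho\le D\le4\}$. Define
\[
 K(\rho)=\int_IG\int_{D\ge\rho}|\nabla u|^2\,dx\,dt,\qquad
 P(\rho)=\int_IG\int_{\rho\le D\le4}|u|^p\,dx\,dt .
\]
We prove two estimates relating these quantities, for $1\le\rho\le2$ and $0<\ell\le1$.

First, integration by parts gives
\[
 \int_IGZ_\rho''\,dt=Z_\rho(t_1)+Z_\rho(t_2)-2Z_\rho\bigl(\tfrac{t_1+t_2}2\bigr)=O(1).
\]
Multiply~\eqref{e:Z} by $G$ and integrate. Since $E(u)\le1$, we have $|E(u)|\le2-E(u)$, and so
\begin{equation}\label{e:KP}
 \int_IG\,|E(u)|\,dt+\ell^4K(\rho+\ell)\lesssim1+P(\rho).
\end{equation}

Second, cover $\{\rho\le D\le4\}$ by $O(\ell^{-d})$ balls of radius $h=\ell r/8$ with centers in this set. Each doubled ball lies in $\{D\ge\rho-\ell\}$, and has mass at most $\varepsilon^2$ by~\eqref{e:admissible}. Decompose the interior of $I$ into nonoverlapping compact intervals $J$ such that $|J|\le G\le2|J|$ on $J$. Apply Lemma~\ref{l:local} to each ball and each $J$, multiply by $|J|$, and sum. The result is
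\[
 P(\rho)\lesssim\ell^{-d-2}\Bigl(|I|+\int_IG\,\bigl(1+\|\nabla u\|_{L^2(\{D\ge\rho-\ell\})}\bigr)\,dt\Bigr).
\]
As $\int_IG\le|I|^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:PK}
 P(\rho)\lesssim\ell^{-d-2}\,|I|\,\bigl(1+K(\rho-\ell)^{1/2}\bigr).
\end{equation}

Now let $\rho_n=1+2^{-n-1}$ and $y_n=1+K(\rho_n)$. Use~\eqref{e:KP} and~\eqref{e:PK} with $\rho=\frac12(\rho_n+\rho_{n+1})$ and $\ell=2^{-n-3}$ to obtain
\[
 y_n\le C\,2^{(d+6)n}\,y_{n+1}^{1/2},\qquad n\ge0 .
\]
The sequence $y_n$ is bounded by $1+K(1)$, which is finite because $u\in C(I;H^1)$. Thus $2^{-n}\log y_n\to0$, and iteration gives
\[
 \log y_0\le\sum_{n\ge0}2^{-n}\bigl(\log C+(d+6)n\log2\bigr)\lesssim1 .
\]
Hence $K(3/2)\lesssim1$. Returning to~\eqref{e:PK} with $\rho=2$ and $\ell=\frac12$, we find
\[
 P(2)\lesssim|I| .
\]
Now~\eqref{e:KP} proves~\eqref{e:kinetic}.

Finally, $N$ is a fixed positive multiple of $Z_2$. By~\eqref{e:Z} and $E(u)\le1$, the negative part of $N''$ satisfies
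\[
 \int_IG\,(N'')_-\,dt\lesssim|I|^2+P(2)\lesssim|I| .
\]
The Dirichlet Green's function of $-\partial_t^2$ on $I$ obeys $0\le\mathcal G(t,s)\le G(s)$. The difference between $N(t)$ and its linear interpolant equals $-\int_I\mathcal G(t,s)N''(s)\,ds$, so~\eqref{e:convex} follows.
\end{proof}

\section{Choosing the centers}

We now show that admissible sets always exist, on time intervals whose length depends only on the mass.

\begin{proposition}\label{p:centers}
Given $M$, there are an integer $L$, a number $0<\lambda\le\frac14$ and a finite set $\mathcal R\subset(0,1]$ with the following property. Let $u$ be normalized on $[t_*-1,t_*+1]$, with mass at most $M$. Then for some $r\in\mathcal R$ there is a $4r$-separated set of at most $L$ points which is admissible at scale $r$ on $[t_*-2\lambda,t_*+2\lambda]$.
\end{proposition}

\begin{proof}
We begin by fixing the parameters. Let $\eta=\varepsilon^2/100$. Choose an integer $L>M/\eta$ and a number $\Lambda\ge4$ with $2M\Lambda^{-2}\le\eta$. Put
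\[
 h_j=\Lambda^{-2L^2(L-j)}\quad(0\le j\le L),\qquad
 \mathcal R=\{\Lambda^{2i-1}h_j:\ 0\le j<L,\ 1\le i\le L^2\}.
\]
Let $C_*$ be the largest of the constants in Proposition~\ref{p:virial} for $r\in\mathcal R$. Choose $\lambda>0$ so that $2^{L+1}\lambda\le\min(1,\eta/C_*)$, and set
\[
 J_j=[t_*-2^j\lambda,\ t_*+2^j\lambda].
\]
On every subinterval of $J_L$, the error term in~\eqref{e:convex} is then at most $\eta$.

\smallskip
\emph{Step 1: a nearly maximal configuration.} Define
\[
 a_j=\sup\{\mu_t(B(Y,h_j)):\ t\in J_j,\ \#Y\le j\},\qquad0\le j\le L .
\]
These numbers lie in $[0,M]$ and are nondecreasing in $j$. Hence there is $j<L$ with $a_{j+1}\le a_j+\eta$. Write $a=a_j$. Choose $t'\in J_j$ and a set $Y$ of at most $j$ points with $\mu_{t'}(B(Y,h_j))\ge a-\eta$.

There are fewer than $L^2$ distances between distinct points of $Y$. So for some $1\le i\le L^2$, none of them lies in $(r/\Lambda,\Lambda r]$, where $r=\Lambda^{2i-1}h_j$. Observe that
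\[
 h_j\le r/\Lambda,\qquad2r\le h_{j+1}.
\]
Let $X$ be a maximal $4r$-separated subset of $Y$. Every point of $Y$ is within distance $4r$ of $X$, and therefore within distance $r/\Lambda$. Consequently $B(Y,h_j)\subset B(X,2r/\Lambda)$, and $w\ge1-2\Lambda^{-2}$ on this set. Here $w$ and $N$ are those associated with $X$ and $r$. It follows that
\begin{equation}\label{e:Nlower}
 N(t')\ge a-2\eta .
\end{equation}

\smallskip
\emph{Step 2: maximality implies admissibility.} Let $t\in J_{j+1}$ and $x\in\R^d$. The set $\Omega=B(X,2r)\cup B(x,r/4)$ is covered by $j+1$ balls of radius $h_{j+1}$, so $\mu_t(\Omega)\le a+\eta$. In particular,
\begin{equation}\label{e:Nupper}
 N(t)\le a+\eta\qquad\text{for all }t\in J_{j+1}.
\end{equation}
If moreover $\dist(x,X)\ge r$, then~\eqref{e:w} gives
\[
 \tfrac15\mu_t(B(x,r/4))\le\int_\Omega(1-w)\,d\mu_t\le a+\eta-N(t).
\]
Since $100\eta=\varepsilon^2$, the set $X$ is admissible on every subinterval of $J_{j+1}$ on which $N\ge a-19\eta$.

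\smallskip
\emph{Step 3: convexity preserves maximality.} Let $[t_1,t_2]$ be the connected component of
\[
 \{t\in J_{j+1}:N(t)\ge a-19\eta\}
\]
which contains $t'$. By~\eqref{e:Nlower} and continuity, $t_1<t'<t_2$. Write $t'=\theta t_1+(1-\theta)t_2$. Step~2 allows us to apply~\eqref{e:convex} on $[t_1,t_2]$, and we get
\begin{equation}\label{e:trap}
 a-3\eta\le\theta N(t_1)+(1-\theta)N(t_2).
\end{equation}

Suppose $t_1$ is not the left endpoint of $J_{j+1}$. Then $N(t_1)=a-19\eta$. By~\eqref{e:trap} we cannot also have $N(t_2)=a-19\eta$, so $t_2$ is the right endpoint of $J_{j+1}$. Since $t'\in J_j$, this forces
\[
 \theta=\frac{t_2-t'}{t_2-t_1}\ge\frac14 .
\]
By~\eqref{e:Nupper}, the right side of~\eqref{e:trap} is then at most
\[
 \tfrac14(a-19\eta)+\tfrac34(a+\eta)=a-4\eta,
\]
which is a contradiction. The same reasoning applies to $t_2$. Hence $[t_1,t_2]=J_{j+1}$, and $X$ is admissible on $J_{j+1}\supset J_1$.
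\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:apriori}]
Fix $t_*\in[-1,1]$, and let $X_*$ be the set supplied by Proposition~\ref{p:centers}. It is admissible on $J_1=[t_*-2\lambda,t_*+2\lambda]$ at some scale $r\in\mathcal R$.

Delete from $X_*$ every point $y$ such that $\mu_t(B(y,2r))\le\varepsilon^2$ for all $t\in J_1$. The remaining set is still admissible. Indeed, if $|x-y|<r$ for a deleted point $y$, then $B(x,r/4)\subset B(y,2r)$.

Apply~\eqref{e:kinetic} on $J_1$ to the remaining set, again denoted $X_*$. Since $G\ge\lambda$ on $[t_*-\lambda,t_*+\lambda]$ and $r\le1$,
\[
 \int_{t_*-\lambda}^{t_*+\lambda}\Bigl(|E(u(t))|+\int_{\dist(x,X_*)>2}|\nabla u|^2\,dx\Bigr)dt\le C_*/\lambda .
\]
Cover $[-1,1]$ by $O(1/\lambda)$ such intervals, and let $X$ be the union of the corresponding sets.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

The assertions are invariant under~\eqref{e:scaling}. By Lemma~\ref{l:normal} we may therefore assume that $u$ is normalized on $[0,T)$. For $0<\tau\le\min(1,T/5)$, the rescaled solution $u_\tau$ with $t_0=T-3\tau$ is normalized on $[-2,2]$. Theorem~\ref{t:apriori} provides a set $X_\tau$ of at most $C$ points such that
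\begin{equation}\label{e:dyadic}
 \int_{I_\tau}\int_{\dist(x,X_\tau)>2\sqrt\tau}|\nabla u|^2\,dx\,dt\le C,\qquad I_\tau=[T-4\tau,T-2\tau].
\end{equation}
Each $y\in X_\tau$ also satisfies
\begin{equation}\label{e:active}
 \mu_t(B(y,2\sqrt\tau))>\varepsilon^2\quad\text{for some }t\in[T-5\tau,T-\tau].
\end{equation}
Throughout this section, $C$ depends only on $d$ and $M$.

\subsection{The limiting measure}

Let $\phi$ be real, bounded and $1$-Lipschitz. We flatten it on the exceptional balls by setting
\[
 W=\bigcup_{y\in X_\tau}[\phi(y)-2\sqrt\tau,\ \phi(y)+2\sqrt\tau],\qquad
 \tilde\phi(x)=\int_0^{\phi(x)}1_{\R\setminus W}(s)\,ds .
\]
Then $\tilde\phi$ is $1$-Lipschitz and constant on each ball $B(y,2\sqrt\tau)$ with $y\in X_\tau$. Moreover $|\phi-\tilde\phi|\le|W|\le C\sqrt\tau$. For $t,t'\in I_\tau$, the identity~\eqref{e:flux} and the bound~\eqref{e:dyadic} give
\[
 \Bigl|\int\phi\,d\mu_t-\int\phi\,d\mu_{t'}\Bigr|
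 \le CM\sqrt\tau+M^{1/2}\int_{I_\tau}\|\nabla u\|_{L^2(\{\dist(x,X_\tau)>2\sqrt\tau\})}\,ds
 \le C\sqrt\tau .
\]
Sum this over $\tau=2^{-n}(T-t)/4$ with $n\ge0$. For $t$ near $T$ and all $t'\in[t,T)$, we obtain
\begin{equation}\label{e:cauchy}
 \Bigl|\int\phi\,d\mu_t-\int\phi\,d\mu_{t'}\Bigr|\le C\sqrt{T-t}\,\|\nabla\phi\|_{L^\infty}
\end{equation}
for every bounded Lipschitz $\phi$.

Taking for $\phi$ a cutoff to $\{|x|\ge R\}$ with $\|\nabla\phi\|_{L^\infty}\le1/R$, we see that the family $(\mu_t)$ is tight. By~\eqref{e:cauchy}, it converges weakly as $t\to T$ to a measure $\mu$ of total mass $M$, and
\begin{equation}\label{e:rate}
 \Bigl|\int\phi\,d\mu_t-\int\phi\,d\mu\Bigr|\le C\sqrt{T-t}\,\|\nabla\phi\|_{L^\infty}.
\end{equation}

\subsection{The singular set}

Define the finite set
\[
 S=\{x:\mu(\{x\})\ge\varepsilon^2/4\}=\{x_1,\dots,x_k\},\qquad m_j=\mu(\{x_j\}).
\]
We claim that every sufficiently small ball with $\mu$-mass at least $\varepsilon^2/2$ meets $S$. If not, there is a sequence of such balls which miss $S$ and whose radii tend to zero. Since $\mu$ is finite, a subsequence of their centers converges to a point $x$. Then $\mu(\{x\})\ge\varepsilon^2/2$, so $x\in S$ and the balls do not contain $x$. But $\mu(B(x,h)\setminus\{x\})\to0$ as $h\to0$, a contradiction.

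Let $y\in X_\tau$. Apply~\eqref{e:rate} at the time given by~\eqref{e:active}, with a cutoff which equals $1$ on $B(y,2\sqrt\tau)$, vanishes outside $B(y,(A+2)\sqrt\tau)$, and has gradient at most $(A\sqrt\tau)^{-1}$. For $A=A(d,M)$ large this yields
\[
 \mu\bigl(B(y,(A+2)\sqrt\tau)\bigr)\ge\varepsilon^2-C/A\ge\varepsilon^2/2 .
\]
When $\tau$ is small, the claim shows that $\dist(y,S)\le(A+2)\sqrt\tau$. Together with~\eqref{e:dyadic}, this proves (iii).

By the Cauchy--Schwarz inequality on dyadic time intervals, (iii) implies
\begin{equation}\label{e:L1}
 \int_0^T\|\nabla u(t)\|_{L^2(\{\dist(x,S)\ge h\})}\,dt<\infty\qquad\text{for every }h>0 .
\end{equation}

\subsection{Convergence away from the singular set}

Let $x_0\notin S$. Choose $0<h\le\frac12$ so that $B(x_0,2h)$ misses $S$ and has $\mu$-mass less than $\varepsilon^2$. Then $\mu_t(B(x_0,2h))\le\varepsilon^2$ for all $t$ in some interval $[t_0,T)$. Apply Lemma~\ref{l:local} on $[t_0,t_1]$, use~\eqref{e:L1}, and let $t_1\to T$. This shows that $u\in L^p([t_0,T)\times B(x_0,h))$. Hence
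\begin{equation}\label{e:Lp}
 u\in L^p([0,T)\times\Omega)\qquad\text{for every compact }\Omega\subset\R^d\setminus S .
\end{equation}

For $\chi\in C_c^\infty(\R^d)$ we have
\begin{equation}\label{e:cutoff}
 \Bigl(i\partial_t+\frac12\Delta\Bigr)(\chi u)=-\chi|u|^{\frac4d}u+g_\chi,\qquad g_\chi=\nabla\chi\cdot\nabla u+\frac12u\Delta\chi+\chi Vu .
\end{equation}
By~\eqref{e:L1}, $g_\chi\in L^1_tL^2_x([0,T)\times\R^d)$ provided that $\nabla\chi$ vanishes near $S$. If $\chi$ itself vanishes near $S$, the nonlinear term belongs to $L^{p'}_{t,x}$ by~\eqref{e:Lp}. Then $\chi u(t)$ converges in $L^2$ as $t\to T$.

Thus $u(t)$ converges in $L^2_{\mathrm{loc}}(\R^d\setminus S)$ to a function $u^*$, which lies in $L^2(\R^d)$ by Fatou's lemma. By tightness,
\begin{equation}\label{e:strong}
 u(t)\to u^*\quad\text{in }L^2(\{\dist(x,S)\ge h\})\text{ for every }h>0 .
\end{equation}
Therefore $\mu=|u^*|^2\,dx+\sum_jm_j\delta_{x_j}$. This gives the identity for $M$, and~\eqref{e:rate} becomes (i).

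To prove (ii), use $\phi=(1-|x-x_j|/R(t))_+$ in~\eqref{e:rate}:
\[
 \mu_t(B(x_j,R(t)))\ge m_j-C\sqrt{T-t}/R(t)=m_j-o(1).
\]
On the other hand, for each small $h>0$,
\[
 \limsup_{t\to T}\mu_t(B(x_j,h))\le m_j+\int_{B(x_j,h)}|u^*|^2\,dx .
\]
Letting $h\to0$ gives the first limit in (ii). The two inequalities also show that the mass of $u(t)$ in $\{R(t)<|x-x_j|\le h\}$ is at most $\int_{B(x_j,h)}|u^*|^2+o(1)$. Combined with~\eqref{e:strong}, this gives the second limit.

\subsection{The size of the atoms}

Suppose that $m_j<\|Q\|_{L^2}^2$ for some $j$. Choose $\chi\in C_c^\infty$ with $0\le\chi\le1$, equal to $1$ near $x_j$ and to $0$ near the other points of $S$. We may take its support so small that
\[
 \int\chi^2\,d\mu<M_1<\|Q\|_{L^2}^2
\]
for some $M_1$. By~\eqref{e:cutoff}, the function $v=\chi u$ solves
\[
 \Bigl(i\partial_t+\frac12\Delta\Bigr)v+|v|^{\frac4d}v=f+g_\chi,\qquad f=(\chi^{1+\frac4d}-\chi)|u|^{\frac4d}u .
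\]
The function $f$ is supported in a compact subset of $\R^d\setminus S$. By~\eqref{e:L1} and~\eqref{e:Lp},
\[
 \sigma(t_0):=\|f\|_{L^{p'}([t_0,T)\times\R^d)}+\|g_\chi\|_{L^1_tL^2_x([t_0,T)\times\R^d)}\to0\qquad\text{as }t_0\to T .
\]

For $t_0$ near $T$ we have $\|v(t_0)\|_{L^2}^2\le M_1$. Let $U$ be the solution in Theorem~\ref{t:dodson} with $U(t_0)=v(t_0)$. Divide $[t_0,T)$ into intervals on each of which $\|U\|_{L^p_{t,x}}$ is less than a small dimensional constant. The number of intervals is bounded independently of $t_0$. On a compact initial segment of one of them, with left endpoint $s$, the difference $z=v-U$ satisfies
\[
 \|z\|_{L^\infty_tL^2_x}+\|z\|_{L^p_{t,x}}\lesssim\|z(s)\|_{L^2}+\sigma(t_0)+\bigl(\|U\|_{L^p_{t,x}}^{4/d}+\|z\|_{L^p_{t,x}}^{4/d}\bigr)\|z\|_{L^p_{t,x}}
\]
by~\eqref{e:str}. If $t_0$ is close enough to $T$, a continuity argument on successive intervals gives
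\[
 \|z\|_{L^p([t_0,T)\times\R^d)}\lesssim_{M_1}\sigma(t_0).
\]
Hence $v\in L^p([t_0,T)\times\R^d)$, and its equation shows that $v(t)$ converges in $L^2$ as $t\to T$. So $\mu$ has no atom at $x_j$, contrary to the definition of $S$. We conclude that $m_j\ge\|Q\|_{L^2}^2$ for all $j$.

It remains to prove the last assertion of the theorem. If $S$ is empty, then $\{u(t)\}$ is precompact in $L^2$ by~\eqref{e:strong}. All sufficiently small cubes then carry mass at most $\varepsilon^2$ at all times. By~\eqref{e:gn},
\[
 \int|u(t)|^p\,dx\le\tfrac14\|\nabla u(t)\|_{L^2}^2+O(1).
\]
Since $E(u(t))\le1$, the gradient stays bounded. Conversely, if the gradient is bounded, then so is $\|u(t)\|_{L^p}$, and $\mu$ has no atoms. This completes the proof of Theorem~\ref{t:main}. \qed

\section{Negative energy and global solutions}

In this section $V=0$.

\begin{proof}[Proof of Theorem~\ref{t:negative}]
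Suppose $u$ exists on $[t_0-2\tau,t_0+2\tau]$. The rescaled solution $u_\tau$ has energy $\tau E<0$, so it is normalized on $[-2,2]$ regardless of the size of $\tau$. Theorem~\ref{t:apriori} gives $2\tau|E|\le C(d,M)$. The maximal interval of existence therefore has length at most $2C(d,M)/|E|$. By the local theory in $H^1$, the gradient norm tends to infinity at both of its endpoints.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:global}]
Define $v$ on $[-1,0)\times\R^d$ by the pseudoconformal transformation
\[
 u(t,x)=t^{-d/2}e^{\frac{i|x|^2}{2t}}\,v\Bigl(-\frac1t,\frac xt\Bigr),\qquad t\ge1 .
\]
Then $v\in C([-1,0);\Sigma)$ solves the same equation and has the same mass. Apply Theorem~\ref{t:main} to $v$ at the final time $0$. This gives a limit $v^*\in L^2$, points $v_1,\dots,v_k$, and masses $m_j$.

Define $u_+$ by $\widehat{u_+}=i^{d/2}v^*$, using the unitary Fourier transform. The standard asymptotics of the free flow give
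\[
 \Bigl\|e^{\frac{it\Delta}2}u_+-t^{-d/2}e^{\frac{i|x|^2}{2t}}v^*(x/t)\Bigr\|_{L^2}\to0\qquad\text{as }t\to\infty .
\]
The ball $B(v_jt,R(t))$ corresponds to $B(v_j,R(t)/t)$ at the time $s=-1/t$. The latter radius tends to zero, and its ratio to $\sqrt{|s|}$ is $R(t)/\sqrt t$, which tends to infinity. Both limits now follow from part (ii) of Theorem~\ref{t:main}.
\end{proof}

\end{document}
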